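\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\bG}{\mathbf G}
\newcommand{\Hcb}{H_{\mathrm{cb}}}
\newcommand{\Hb}{H_{\mathrm b}}
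\newcommand{\Hc}{H_{\mathrm c}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sH}{\mathsf H}

\title[Uniform vanishing of fourth bounded cohomology]
{The Fourth Bounded Cohomology of Complex Lie Groups and of
Chevalley Groups over the Algebraic Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the abstract groups $\Sp(2r,\Qbar)$ and $\SO(2r+1,\Qbar)$
have no real bounded cohomology in degree four. The same holds for every
split reductive group over an algebraic extension of a global field
without real embeddings, and for the continuous bounded cohomology of
every connected complex Lie group. In all these cases, bounded
four-cocycles have primitives whose norm is controlled by the largest
rank of a simple factor. A calculation with Steinberg modules reduces
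simple groups to $\SL(2)$. Product measures and the Kalton--Roberts
theorem give an estimate for direct products that is independent of the
number of factors. This estimate passes to arithmetic lattices and to
their unions.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $K$ be an algebraic extension, possibly infinite, of $\QQ$ or of
$\mathbb F_p(t)$, and let $\bG$ be a split reductive group over $K$. We
give $\bG(K)$ the discrete topology, so its continuous bounded cohomology
$\Hcb$ is its bounded cohomology $\Hb$ as an abstract group. Complex Lie
groups carry their manifold topology. In either case, the \emph{simple
factors} are those of the quotient by the radical.

\begin{theorem}\label{thm:main}
For every $r\ge1$ there is a constant $C_r$ with the following property.
Let $G$ be
\begin{enumerate}
\item[(i)] a connected complex Lie group, or
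\item[(ii)] a group $\bG(K)$ as above, where $K$ has no embedding in $\RR$,
\end{enumerate}
and suppose that every simple factor has rank at most $r$. Then every
bounded continuous real four-cocycle $c$ on $G$ has a continuous
primitive $f$ with
\[
 \|f\|_\infty\le C_r\|c\|_\infty .
\]
In particular $\Hcb^4(G;\RR)=0$, and for every $r\ge1$,
\[
 \Hb^4(\Sp(2r,\Qbar);\RR)=0,\qquad \Hb^4(\SO(2r+1,\Qbar);\RR)=0 .
\]
\end{theorem}

The closest earlier result is that of Gu--Cheng--Qi \cite{GCQ}, who
proved that $\Hcb^4$ vanishes for $\Sp(2r,\CC)$ and $\SO(2r+1,\CC)$. The
case $r=1$ is due to Bucher--Savini \cite{BS}. Part (i) covers all Lie
types, and its constant does not depend on the number of simple factors.
Part (ii) makes no regularity assumption on the cocycle. It also implies
the theorem of \cite{GCQ}, because restriction from $\bG(\CC)$ to the
lattice $\bG(\ZZ[i])$ is injective in bounded cohomology for semisimple
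$\bG$, and factors through $\bG(\Qbar)$. Our proof uses \cite{BS} but not
\cite{GCQ}.

We shall see that the comparison map $\Hcb^n\to\Hc^n$ is injective for
$n\le4$ for every complex simple group. For $n=3$ and classical groups
this was known; see De la Cruz Mengual \cite{DLC}. The range is optimal,
since Kupers--Rudenko--Sierra \cite{KRS} showed that injectivity fails
for $\SL(3,\CC)$ in degree five.

Monod \cite{Mon10,Mon24} identified the bounded cohomology of an
$S$-arithmetic group, below twice the rank, with that of its archimedean
factors. This treats one arithmetic group at a time. To pass to a
directed union one needs primitives with a common bound, as in the work
of Fournier-Facio--L\"oh--Moraschini \cite{FLM}. An exhaustion of
$\bG(\Qbar)$ involves unboundedly many places, and each complex place
carries its own volume class in degree three. The main new step,
Theorem~\ref{thm:product}, gives a common bound in this situation.

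The condition on real embeddings cannot be dropped
(Corollary~\ref{cor:sharp}). Two questions are left unsettled. We do not
know whether (ii) holds for arbitrary algebraically closed fields, in
particular for $\CC$ made discrete. Nor do we know whether $C_r$ can be
taken independent of $r$. Our constants come from compactness arguments
and are not explicit.

\subsection{Borel cochains and primitive moduli}
Let $G$ be a locally compact second countable group. Its bar construction
$BG$ has $G^n$ as its set of $n$-simplices. A \emph{cochain} is a locally
bounded Borel function on $G^n$, or equivalently a left invariant one on
$G^{n+1}$. A primitive of $c$ is a cochain $f$ with $df=c$.

For a complex $D$ of Banach spaces, let $\kappa_n(D)\in[0,\infty]$ be the
infimum of the numbers $C$ such that every $c\in dD^{n-1}$ has a
primitive of norm at most $C\|c\|$. This is dual to the uniform boundary
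condition of Matsumoto--Morita \cite{MM}. When $H^n(D)=0$ it is the
vanishing modulus of \cite{FLM}. By the open mapping theorem, it is
finite whenever $H^n(D)$ is finite dimensional. We write $\kappa_n(G)$
for the modulus of the complex of bounded cochains.

Let $u_0,u_1,\ldots$ be independent random elements of $G$ with a common
continuous, compactly supported density. In homogeneous coordinates, put
\begin{align*}
 \sS F(g_0,\ldots,g_n)&=\mathbb E\,F(g_0u_0,\ldots,g_nu_n),\\
 \sH F(g_0,\ldots,g_{n-1})&=\sum_{j=0}^{n-1}(-1)^j\,
   \mathbb E\,F(g_0u_0,\ldots,g_ju_j,g_j,\ldots,g_{n-1}).
\end{align*}
Then $\sS$ is a cochain map with values in continuous cochains, and on
$n$-cochains
\begin{equation}\label{eq:smoothing}
 1-\sS=d\sH+\sH d,\qquad \|\sS\|\le1,\qquad\|\sH\|\le n .
\end{equation}
Both operators also act on continuous cochains and on $L^\infty$ classes.
Hence cochains compute $\Hc^\bullet(G)$ and bounded cochains compute
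$\Hcb^\bullet(G)$.

\begin{lemma}[Change of resolution]\label{lem:resolution}
Let $D$ be the complex of continuous bounded cochains, the complex of
$L^\infty$ cochains, or the complex of invariants of a strong resolution
of $\RR$ by relatively injective $G$-modules. Then $D$ computes
$\Hcb^\bullet(G)$, and for $n\le4$,
\[
 \kappa_n(D)\le C\kappa_n(G)+C,\qquad \kappa_n(G)\le C\kappa_n(D)+C.
\]
In the first two cases $C$ is absolute. In the third it depends only on
the norms of the differentials and contracting homotopies in degrees at
most five. The same inequalities, with $C$ absolute, relate $\kappa_n(G)$
and $\kappa_n(G/A)$ for a closed amenable normal subgroup $A$.
\end{lemma}
\begin{proof}
Suppose that $\varphi:D\to D'$ and $\psi:D'\to D$ are cochain maps with
$1-\psi\varphi=dh+hd$, and that $\varphi,\psi,h$ have norm at most $M$.
If $c$ is a coboundary and $\varphi c=df'$, then $c=d(\psi f'+hc)$. Thus
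$\kappa_n(D)\le M^2\kappa_n(D')+M$. With \eqref{eq:smoothing}, this
settles the first two cases.

For the third, compare with the $L^\infty$ resolution by
\cite[Section~7.2]{Mon01}. The maps and homotopies there are constructed
degree by degree. Each step composes earlier maps with a differential and
a contracting homotopy, and then applies the norm-one equivariant
projection given by relative injectivity. Their norms are therefore
bounded as stated. For the last assertion, use the resolution
$L^\infty((G/A)^{\bullet+1})$, which is relatively injective by
\cite[Theorem~5.7.1]{Mon01}.
\end{proof}

We collect the principal results that are quoted from the literature.

\begin{proposition}[Known results]\label{prop:inputs}\leavevmode
\begin{enumerate}
\item[(a)] The comparison map of $\SL(2,\CC)$ is bijective in degrees at
most four.
\item[(b)] Let $\bG$ be a simply connected simple Chevalley group. The
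spaces $\Hc^n(\bG(\CC))$ for $n=1,2,3,4$ have dimensions $0,0,1,0$. For a
non-archimedean local field $k$, one has $\Hc^n(\bG(k))=0$ for $n>0$.
\item[(c)] There is a first quadrant spectral sequence converging to
$\Hcb^\bullet(G_1\times G_2)$ with $E_2^{p,q}=\Hcb^p(G_2;\Hcb^q(G_1))$
whenever $\Hcb^q(G_1)$ is Hausdorff.
\item[(d)] The map from a connected simplicial commutative monoid to its
degreewise group completion is an isomorphism in homology.
\item[(e)] Let $\phi$ be a real function on the subsets of a finite set.
Suppose that $\phi(\emptyset)=0$ and
$|\phi(A\cup B)-\phi(A)-\phi(B)|\le\varepsilon$ for disjoint $A,B$. Then
$\phi$ is uniformly within $45\varepsilon$ of an additive set function.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) is \cite{BM} in degrees at most three, where it rests on a
theorem of Bloch, and \cite[Theorem~5]{BS} in degree four. The first half
of (b) follows from the van Est isomorphism with the cohomology of the
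compact form \cite{BW}; the second is \cite[Corollary~2]{CW}. Part (c) is
\cite[Proposition~12.2.2]{Mon01}, part (d) is a case of the group
completion theorem \cite{Quillen}, and part (e) is the theorem of
Kalton--Roberts \cite[Theorem~4.1]{KR}.
\end{proof}

\subsection{Outline of the proof}
Call $G$ \emph{$\kappa$-admissible} if
\begin{equation}\label{eq:admissible}
 \begin{gathered}
 \Hcb^2(G)=\Hcb^4(G)=0,\qquad \dim\Hcb^3(G)\le1,\\
 \kappa_n(G)\le\kappa\quad(n=2,3,4).
 \end{gathered}
\end{equation}
Section~\ref{sec:homology} is algebraic. It shows that, up to degree
three, the rational homology of a Chevalley group is carried by the
normalizer of a torus and the root subgroups $\SL(2)$. Since this holds
over an elementary class of fields, the corresponding chain homotopies
have bounded length. Section~\ref{sec:local} deduces that a simple
Chevalley group over a local field other than $\RR$ is
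$\kappa$-admissible, with $\kappa$ independent of the field.

Section~\ref{sec:products} bounds $\kappa_4$ for all finite products of
$\kappa$-admissible groups. Tensoring fillings from the factors would
multiply their norms. We replace signed measures by probability measures,
whose tensor products have norm one. What remains is an almost additive
function of the degree-three periods, and
Proposition~\ref{prop:inputs}(e) applies to it.
Section~\ref{sec:arithmetic} transfers the bound to arithmetic groups and
proves Theorem~\ref{thm:main}.

\subsection{Conventions}
Topological groups are locally compact and second countable. Cohomology
has trivial real coefficients. Homology is that of abstract groups or of
simplicial sets, with rational coefficients unless a module is displayed.
Functions carry the supremum norm, and measures the total variation norm.
For a finite chain $b=\sum q_a[\sigma_a]$ with distinct simplices
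$\sigma_a$, we put $|b|=\sum|q_a|$.

\section{Homology relative to rank-one subgroups}\label{sec:homology}

Fix a simply connected simple Chevalley group $\bG$ and an infinite field
$k$ in which $-1$ is a sum of squares. Put $G=\bG(k)$. Let $T$ be the
standard maximal torus, $N$ its normalizer, and $\Delta$ the set of
simple roots. Each root $\alpha$ gives a subgroup
$G_\alpha\cong\SL(2,k)$, in which $N_\alpha=N\cap G_\alpha$ is the
monomial subgroup. Define the simplicial subset
\begin{equation}\label{eq:Y}
 Y=BN\cup\bigcup_{\alpha\in\Delta}BG_\alpha\subset BG .
\end{equation}

\begin{theorem}\label{thm:relative}
One has $H_j(BG,Y)=0$ for $j\le3$.
\end{theorem}

For $\SL(n)$, much finer information on third homology is available from
the work of Suslin and of Hutchinson--Tao; see \cite{HT}. The argument
below treats all types at once.

\subsection{Levi subgroups and rank one}
For $I\subset\Delta$, let $L_I$ be the standard Levi subgroup and put
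$M_I=N\cap L_I$. Thus $L_\emptyset=T$ and $L_I\cap L_J=L_{I\cap J}$.

\begin{lemma}[Unipotent radicals]\label{lem:unipotent}
Let $J\subset I$, and let $P_J=L_J\ltimes U$ be the corresponding
standard parabolic subgroup of $L_I$. Then
$H_\bullet(L_J)\to H_\bullet(P_J)$ is an isomorphism.
\end{lemma}
\begin{proof}
In positive characteristic $U$ is locally finite, hence rationally
acyclic. In characteristic zero, choose a central cocharacter $\lambda$
of $L_J$ that is positive on the roots of $U$. Then $U$ has a finite
central series whose quotients are rational vector spaces on which
$\lambda(2)$ acts by scalars $2^m$ with $m\ge1$. The homology of a
rational vector space is its exterior algebra. Hence, for $q>0$, the
space $H_q(U)$ has a finite filtration with quotients of the same kind,
and $\lambda(2)-1$ is invertible on it. A central element acts trivially
on $H_\bullet(L_J;H_q(U))$, so these groups vanish. The Hochschild--Serre
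spectral sequence finishes the proof.
\end{proof}

Let $\cR$ be the kernel of the boundary map
$\Lambda^2\QQ[\PP^1(k)]\to\QQ[\PP^1(k)]$, which sends $x\wedge y$ to
$[y]-[x]$.

\begin{lemma}[Rank one]\label{lem:rank-one}
One has $H_0(\SL(2,k);\cR)=0$, and $H_j(G_\alpha,N_\alpha)=0$ for $j\le2$.
\end{lemma}
\begin{proof}
We may take $G=G_\alpha$. The module $\cR$ is spanned by the boundaries
of triples of distinct points. Its coinvariants are therefore spanned by
the classes $\langle a\rangle$ of the boundaries of $(\infty,0,a)$, for
$a\in k^\times$. Diagonal matrices and translations give
$\langle ab^2\rangle=\langle a\rangle$ and
$\langle-a\rangle=-\langle a\rangle$. If $a+b\ne0$, the map
$x\mapsto-1/x$ shows that $(0,a,a+b)$ has class $\langle ab(a+b)\rangle$.
The four faces of $(\infty,0,a,a+b)$ then give
\[
 \langle a\rangle+\langle b\rangle
 =\langle a+b\rangle+\langle ab(a+b)\rangle .
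\]
These three relations present the Witt group of $k$, which is torsion
because $-1$ is a sum of squares \cite[Chapters~III and~IV]{MH}. The
rational coinvariants therefore vanish.

Let $\St=\Lambda^2\QQ[\PP^1(k)]/\cR$. This is the augmentation kernel in
$\QQ[\PP^1(k)]=\QQ[G/P_\emptyset]$. The exterior square is a direct
summand of $\QQ[G/T]$, the module of ordered pairs of distinct points. By
the first assertion, $H_1(T)\to H_1(G;\St)$ is onto. Its composite with
the map to $H_1(P_\emptyset)=H_1(T)$ is multiplication by $\pm2$, since
the Weyl element inverts $T$. Thus $H_1(G;\St)\to H_1(P_\emptyset)$ is
injective. By the long exact sequence,
$H_2(T)=H_2(P_\emptyset)\to H_2(G)$ is onto. As $H_1(N)=H_1(G)=0$, the
second assertion follows.
\end{proof}

\subsection{Steinberg modules}
Let $\St_I$ be the top reduced homology of the Tits building of $L_I$. By
the Solomon--Tits theorem, the other reduced homology groups vanish, and
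the apartments containing a fixed chamber give a basis of $\St_I$
\cite{AB}. The group $M_I$ acts on the orientation of the standard
apartment $\Sigma$ by the sign character $\sgn$ of its Weyl group. The
proof of the next lemma uses a presentation of $\St_I$ by three-term
relations, of the kind found by Bykovski\u\i{} \cite{Byk} for modular
symbols.

\begin{lemma}\label{lem:Steinberg}
If $|I|\ge2$, then $H_j(M_I;\sgn)=H_j(L_I;\St_I)=0$ for $j=0,1$.
\end{lemma}
\begin{proof}
Let $X_*$ be the cocharacter lattice. The group $H_j(M_I;\sgn)$ is the
sign-isotypic part of $H_j(T)$. This is zero for $j=0$. For $j=1$ we have
$H_1(T)=X_*\otimes k^\times\otimes\QQ$. A vector of $X_*\otimes\QQ$ that
is negated by two distinct simple reflections is proportional to two
independent coroots, hence zero.

Let $\cA=\Ind_{M_I}^{L_I}\sgn$ be the module of oriented apartments. It
surjects onto $\St_I$, and we have just seen that its homology vanishes
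in degrees zero and one. It suffices to show that the kernel of
$\cA\to\St_I$ has no coinvariants.

Let $\beta$ be a root of $L_I$. Its wall divides $\Sigma$ into two
halves, one of which is fixed pointwise by the upper triangular subgroup
of $G_\beta$. The translates of that oriented half under $G_\beta$ are
chains $\Sigma_x$, indexed by $x\in\PP^1(k)$. The fundamental class of
$\Sigma$ is $\Sigma_\infty-\Sigma_0$. There is a $G_\beta$-map
\[
 \iota_\beta:\Lambda^2\QQ[\PP^1(k)]\longrightarrow\cA,
 \qquad \infty\wedge0\longmapsto[\Sigma],
\]
and its composite with $\cA\to\St_I$ sends $x\wedge y$ to
$\Sigma_x-\Sigma_y$. Hence the $L_I$-submodule $\cR'$ generated by all
the $\iota_\beta(\cR)$ lies in the kernel. By Lemma~\ref{lem:rank-one},
$\cR'$ has no coinvariants.

It remains to show that $\cR'$ is the whole kernel. Fix a chamber $c$,
and consider an apartment not containing it. Translating both, we may
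assume that the apartment is $\Sigma$. Choose a chamber of $\Sigma$
closest to $c$, and an adjacent chamber $c'$ that is strictly closer.
Their common panel lies in the wall of a root $\beta$. The root group is
transitive on the chambers at this panel other than the one in
$\Sigma_\infty$. So $c'$ lies in $\Sigma_z$ for some $z\ne0,\infty$.
Modulo $\cR'$,
\[
 [\Sigma]\equiv\iota_\beta(\infty\wedge z)+\iota_\beta(z\wedge0),
\]
and both apartments on the right contain $c'$. By induction on the
distance to $c$, the apartments containing $c$ span $\cA/\cR'$. They are
independent in $\St_I$, so $\cA/\cR'=\St_I$.
\end{proof}

\subsection{The Levi filtration}
\begin{proof}[Proof of Theorem~\ref{thm:relative}]
For nonempty $I$, put $Z_I=\bigcup_{J\subsetneq I}BL_J$ and
$Z_I'=\bigcup_{J\subsetneq I}BM_J$. We claim that
\begin{equation}\label{eq:layers}
 \begin{aligned}
 H_j(BL_I,Z_I)&\cong H_{j-|I|}(L_I;\St_I),\\
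 H_j(BM_I,Z_I')&\cong H_{j-|I|}(M_I;\sgn).
 \end{aligned}
\end{equation}
By Lemma~\ref{lem:unipotent} and Mayer--Vietoris, we may replace $Z_I$ by
$\bigcup_{J\subsetneq I}BP_J$. The preimage of this union in the
universal cover of $BL_I$ is covered by the full simplicial sets on the
cosets of the maximal standard parabolics. Their nonempty intersections
are contractible, and the nerve of the cover is the building. The
relative chain complex upstairs is thus a free complex with homology
$\St_I$, concentrated in degree $|I|$. This gives the first isomorphism.
For the second, the same argument applies with the Coxeter complex in
place of the building.

Filter $C_\bullet(BG,BN)$ by the images of the subsets
$\bigcup_{|I|\le p}BL_I$. The term $p=0$ vanishes, and for $p\ge1$ the
$p$th quotient is
\[
 \bigoplus_{|I|=p}C_\bullet(BL_I,Z_I)/C_\bullet(BM_I,Z_I').
\]
For $p\ge2$ it is acyclic in degrees at most three, by \eqref{eq:layers}
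and Lemma~\ref{lem:Steinberg}. Hence, for $j\le3$, the group $H_j(G,N)$
is generated by the images of the groups
$H_j(L_{\{\alpha\}},M_{\{\alpha\}})$ with $\alpha\in\Delta$.

The subgroup $G_\alpha$ is normal in $L_{\{\alpha\}}=TG_\alpha$, and
$L_{\{\alpha\}}/M_{\{\alpha\}}=G_\alpha/N_\alpha$. Let $\mathcal I$ be
the augmentation kernel of the permutation module on this set. Then
\[
 H_j(L_{\{\alpha\}},M_{\{\alpha\}})=H_{j-1}(L_{\{\alpha\}};\mathcal I),
 \qquad H_j(G_\alpha,N_\alpha)=H_{j-1}(G_\alpha;\mathcal I).
\]
By Lemma~\ref{lem:rank-one} and Hochschild--Serre, the second group
surjects onto the first for $j\le3$.

Finally, $G_\alpha\cap G_\beta\subset T$ for distinct simple roots, so
$H_j(Y,BN)=\bigoplus_{\alpha\in\Delta}H_j(G_\alpha,N_\alpha)$. This group
vanishes for $j\le2$ and surjects onto $H_j(BG,BN)$ for $j\le3$. The
exact sequence of the triple $(BG,Y,BN)$ proves the theorem.
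\end{proof}

\section{Bounded primitives over local fields}\label{sec:local}

In this section $k$ is $\CC$ or a non-archimedean local field, and
$G=\bG(k)$ has its locally compact topology.

\begin{theorem}[Uniform admissibility]\label{thm:local}
For each simply connected simple Chevalley group $\bG$ there is a number
$\kappa$ such that $\bG(k)$ is $\kappa$-admissible for all these fields
$k$. The comparison map of $\bG(k)$ is injective in degrees at most four.
\end{theorem}

For non-archimedean $k$, the vanishing of bounded cohomology in all
positive degrees is a theorem of Monod \cite{Mon24}. What we need in
addition is a modulus independent of $k$.

\subsection{Homotopies of bounded length}
The next lemma is a Borel and relative form of the support control
principle of \cite{Mon24}. Here the bound on supports comes from
first-order compactness.

\begin{lemma}\label{lem:homotopy}
There are linear maps $h:C_j(BG)\to C_{j+1}(BG)$ and
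$\rho:C_j(BG)\to C_j(Y)$, for $j\le3$, such that
\begin{equation}\label{eq:homotopy}
 1=\partial h+h\partial+\rho .
\end{equation}
Their $\ell^1$ operator norms are bounded in terms of $\bG$ alone.
Moreover, $G^j$ is a finite union of Borel sets, on each of which $h[x]$
and $\rho[x]$ are combinations, with constant coefficients, of simplices
that are Borel functions of $x$.
\end{lemma}
\begin{proof}
Consider the infinite fields in which $-1$ is a sum of four squares. This
class is closed under ultraproducts and contains all our local fields.
Fix $j\le3$ and a finite sequence $(q_l)$ of rational numbers. A
\emph{shape} is a pair $((p_a),(p_b'))$ of finite rational sequences. It
\emph{fills} a tuple $(x_l)$ of $j$-simplices if there are
$(j+1)$-simplices $x_a'$ of $BG$ and $j$-simplices $y_b$ of $Y$ with
\begin{equation}\label{eq:shape}
 \sum_lq_l[x_l]=\partial\sum_ap_a[x_a']+\sum_bp_b'[y_b].
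\end{equation}
The validity of this equation depends only on which of the simplices in
it coincide. The groups $G$, $N$ and $G_\alpha$ are defined by formulas
independent of the field. Thus being filled by a given shape is a
first-order condition on $(x_l)$. So is the condition that
$\sum q_l[x_l]$ be a cycle modulo $Y$.

We claim that finitely many shapes fill all such relative cycles, over
all fields in the class. Otherwise, enumerate the shapes and choose, for
each $m$, a field and a relative cycle not filled by the first $m$
shapes. Their ultraproduct is a relative cycle filled by no shape. This
contradicts Theorem~\ref{thm:relative}.

Now let $k$ be local. For each shape, the solutions $(x,x',y)$ of
\eqref{eq:shape} form a closed subset of a power of $G$, since further
coincidences preserve the equation. This set is $\sigma$-compact. Its
projection to the $x$-variables therefore has Borel image and a Borel
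section over that image. So fillings can be chosen in a Borel way.

Set $h=0$ and $\rho=1$ in degree zero. Suppose that $h$ and $\rho$ have
been defined in degree $j-1$, with coefficients from a finite list
independent of $k$. For $x\in G^j$, the chain $[x]-h\partial[x]$ has
boundary $\rho\partial[x]$. It is thus a cycle modulo $Y$, and its
coefficients again belong to a finite list. Choosing fillings as above
defines $h[x]$ and $\rho[x]$.
\end{proof}

\subsection{Torus normalizers and root subgroups}
\begin{lemma}\label{lem:pieces}
Let $H$ be one of the groups $N$, $N_\alpha$, $G_\alpha$, and let
$1\le n\le3$. Every $n$-cochain $F$ on $H$ with $dF$ bounded can be
written as $F=dv+b$, where $v,b$ are cochains and $b$ is bounded. If $k$
is non-archimedean, one can arrange that $\|b\|\le C\|dF\|$, with $C$
absolute.
\end{lemma}
\begin{proof}
The group $N$ is amenable. By Lemma~\ref{lem:resolution}, $dF=db$ with
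$\|b\|\le C\|dF\|$. Since $k^\times$ is the product of a compact group
with $\RR$ or $\ZZ$, the space $\Hc^n(N)$ consists of the Weyl-invariant
alternating $n$-forms on $X_*\otimes\RR$. Invariance under a reflection
forces the contraction of such a form with the coroot to vanish. The
coroots span, so $\Hc^n(N)=0$ and $F-b$ is a coboundary. The same
argument applies to $N_\alpha$.

For $H=\SL(2,\CC)$, use Proposition~\ref{prop:inputs}(a). Injectivity in
degree $n+1$ gives a bounded $b_0$ with $dF=db_0$. Surjectivity in degree
$n$ makes $F-b_0$ cohomologous to a bounded cocycle.

Let $H=\SL(2,k)$ with $k$ non-archimedean. We follow the method of
aligned chains of Bucher--Monod \cite{BuM}. Fix adjacent vertices $o,o'$
of the Bruhat--Tits tree. Attach to each vertex $x$ the normalized Haar
measure on $\{g:go=x\text{ or }go'=x\}$. Integrating $F$ against these
measures gives an invariant function $f$ of $n+1$ vertices, with
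$\|df\|\le\|dF\|$. Its pullback by $g\mapsto go$ is $\sS F$, where $\sS$
is formed with the Haar measure of the stabilizer of $o$. By
\eqref{eq:smoothing}, it is enough to decompose $f$.

Call a tuple of vertices \emph{aligned} if it lies on a geodesic line.
For any tuple $x$, let $\med(x)$ consist of its entries and the branch
points of their convex hull. This is the vertex set of a finite tree
marked by $x$. For tuples of a given length there are finitely many such
marked trees up to isomorphism. The aligned subsets of $\med(x)$ form a
contractible simplicial complex: the link of a leaf is a cone on its
neighbour, so leaves can be removed one at a time.

By acyclic carriers, there are a chain map $\pi$ into aligned chains and
a homotopy $\eta$ with $1-\pi=\partial\eta+\eta\partial$, such that
$\pi x$ and $\eta x$ are supported in $\med(x)$. Make the choices once
for each type of marked tree. Then $\pi$ and $\eta$ are equivariant, and
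their norms depend only on the degree.

By strong transitivity, invariant functions on aligned tuples correspond
to functions on tuples in one line that are invariant under the infinite
dihedral group. This group is amenable, acts properly on the line, and
has no real cohomology in positive degrees. Hence $f=dv_0+b_0$ on aligned
tuples, with $v_0,b_0$ invariant and $\|b_0\|\le\|df\|$. It follows that
\[
 f=d(v_0\circ\pi+f\circ\eta)+b_0\circ\pi+df\circ\eta .
\]
The last two terms are bounded by an absolute multiple of $\|df\|$.
\end{proof}

\subsection{Gluing of primitives}
\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $1\le n\le3$, and let $F$ be an $n$-cochain on $G$ with $dF$ bounded.
By Lemma~\ref{lem:pieces}, write $F=dv_N+b_N$ on $N$, and
$F=dv_\alpha+b_\alpha$ on $G_\alpha$ for $\alpha\in\Delta$. If $n=1$, we
may take all these $v$ to be zero.

If $n\ge2$, the cochain $v_\alpha-v_N$ on $N_\alpha$ has the bounded
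coboundary $b_N-b_\alpha$. By the same lemma it equals
$dw_\alpha+e_\alpha$, with $e_\alpha$ bounded. Extend $w_\alpha$ and
$e_\alpha$ by zero to $G_\alpha$, and replace the pair
$(v_\alpha,b_\alpha)$ by
$(v_\alpha-dw_\alpha-e_\alpha,\ b_\alpha+de_\alpha)$. Now $v_\alpha=v_N$
on $N_\alpha$.

Since $G_\alpha\cap G_\beta\subset N$ for $\alpha\ne\beta$, these
cochains glue to a cochain $v$ on $Y$. Extend it by zero to $BG$. Then
$F'=F-dv$ is bounded on $Y$. By \eqref{eq:homotopy},
\[
 F'=d(F'\circ h)+b,\qquad b=dF\circ h+F'\circ\rho .
\]
The function $b$ is bounded and Borel, and $db=dF$. This proves
injectivity of the comparison map in degrees two to four. In degree one,
bounded cohomology always vanishes. Proposition~\ref{prop:inputs}(b) now
gives the cohomological conditions in \eqref{eq:admissible}.

If $k$ is non-archimedean, each step above is quantitative, and
$\|b\|\le C\|dF\|$ with $C$ depending only on $\bG$. For the single
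remaining field $\CC$, the moduli are finite because the cohomology is
finite dimensional.
\end{proof}

\section{Products with arbitrarily many factors}\label{sec:products}

\begin{theorem}[Uniform product estimate]\label{thm:product}
For every $\kappa$ there is a constant $C(\kappa)$ such that every finite
product $G$ of $\kappa$-admissible groups satisfies
\[
 \Hcb^4(G)=0,\qquad \kappa_4(G)\le C(\kappa).
\]
\end{theorem}

The vanishing follows from Proposition~\ref{prop:inputs}(c), by induction
on the number of factors. Indeed, if $G_1$ is admissible, the only
possible terms of total degree four are $\Hcb^4(G_2)$ and
$\Hcb^1(G_2)\otimes\Hcb^3(G_1)=0$.

For the estimate, it suffices to show that $\sup_m\kappa_4(G_m)<\infty$
for every sequence of finite products
\[
 G_m=\prod_{i\in I_m}H_i\qquad(m\in\NN)
\]
of $\kappa$-admissible groups. Fix such a sequence, with disjoint index
sets $I_m$. We shall construct finitely many chains that serve for all
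$m$ simultaneously.

\subsection{Families of measures}
A \emph{parameter space} is a standard Borel space $\Theta$ with a Borel
map $m:\Theta\to\NN$. Maps of parameter spaces are Borel and commute with
$m$. Write $*$ for the simplex $(e,\ldots,e)$ in any degree.

Let $\cM_n(\Theta)$ be the vector space of families
\[
 \nu=\bigl(\nu_i(t)\bigr)_{t\in\Theta,\ i\in I_{m(t)}},
 \qquad \sup_{t,i}\|\nu_i(t)\|<\infty,
\]
where $\nu_i(t)$ is a signed measure of total mass zero on $H_i^n$, and
$t\mapsto\nu_i(t)(A)$ is Borel for each Borel set $A$. Pushforward by
faces and degeneracies makes $\cM(\Theta)$ a simplicial vector space,
with $\cM_0(\Theta)=0$. It has simplicial subsets
\[
 \cP(\Theta)\subset\cM^+(\Theta)\subset\cM(\Theta).
\]
A family lies in $\cM^+$ if each $\nu_i(t)$ is nonnegative away from $*$.
It lies in $\cP$ if each $\delta_*+\nu_i(t)$ is a probability measure.
All three constructions are contravariant in $\Theta$.

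A \emph{chain over $\Theta$} is a finite formal rational combination of
simplices of $\cP(\Theta)$. Let $F$ be a bounded $n$-cochain on $G_m$.
For $\nu\in\cP_n(\Theta)$ and $m(t)=m$, put
\[
 \langle F,[\nu]\rangle(t)
 =\int_{G_m^n}F\ d\bigotimes_{i\in I_m}\bigl(\delta_*+\nu_i(t)\bigr),
\]
and extend linearly to chains. This is a Borel function of $t$. Faces act
factor by factor, and a product of probability measures has mass one.
Hence, for chains $b,b'$ over $\Theta$ of degrees $n+1$ and $n$,
\begin{equation}\label{eq:pairing}
 \langle F,\partial b\rangle=\langle dF,b\rangle,\qquad
 \|\langle F,b'\rangle\|\le|b'|\,\|F\| .
\end{equation}
The number $|b'|$ does not depend on $m$. The next lemma shows that no
rational homology is lost by allowing only probability measures.

\begin{lemma}[Probability measures suffice]\label{lem:positive}
The inclusion $\cP(\Theta)\to\cM(\Theta)$ induces an isomorphism on the
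rational homology of the underlying simplicial sets.
\end{lemma}
\begin{proof}
Omit $\Theta$ from the notation. The Jordan decomposition of a Borel
family is Borel, because the $\sigma$-algebras are countably generated.
Hence $\cM$ is the group completion of the connected commutative monoid
$\cM^+$. By Proposition~\ref{prop:inputs}(d), it remains to compare $\cP$
with $\cM^+$.

Let $\mathcal Q$ be either $\cP$ or $\cM^+$. It is connected, convex in
each degree, and contains zero. For $0\le s\le1$, let $[s]$ be the
endomorphism of $H_n(\mathcal Q)$ induced by $\nu\mapsto s\nu$. Let $e_a$
be the self-map of $\mathcal Q^{n+2}$ that sets the $a$th coordinate
equal to zero. By the K\"unneth formula,
\[
 \prod_{a=1}^{n+1}(1-e_a)=0\quad\text{on }H_n(\mathcal Q^{n+2}),
\]
since a homogeneous tensor of degree $n$ has degree zero in one of the
first $n+1$ factors. Take integers $\ell>n$ and $0\le j\le\ell-n-1$.
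Precompose this identity with the diagonal map, and postcompose it with
\[
 (\nu^1,\ldots,\nu^{n+2})\longmapsto
 (\nu^1+\cdots+\nu^{n+1}+j\nu^{n+2})/\ell .
\]
The result is
\[
 \sum_{a=0}^{n+1}(-1)^a\binom{n+1}{a}\Bigl[\frac{j+a}\ell\Bigr]=0 .
\]
Thus $j\mapsto[j/\ell]$ is a polynomial of degree at most $n$ on
$\{0,\ldots,\ell\}$. In particular, the identity $[1]$ is a rational
combination of $[0],[1/\ell],\ldots,[n/\ell]$.

Given a finite chain in $\cM^+$, these $n+1$ scalings carry it into $\cP$
once $\ell$ is large. Applying this to a cycle proves that
$H_n(\cP)\to H_n(\cM^+)$ is onto. Applying it to a chain that bounds a
given cycle of $\cP$ proves injectivity.
\end{proof}

\subsection{Periods}
The $L^\infty$ cochain complex of $H_i$ is the dual of the chain complex
$L^1(H_i^\bullet)$. By admissibility, Lemma~\ref{lem:resolution} and the
closed range theorem, there is a constant $\kappa'$, depending only on
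$\kappa$, with the following property.
\begin{equation}\label{eq:filling}
 \parbox{.8\textwidth}{For $n=1,2,3$, every $\zeta\in L^1(H_i^n)$ that is
 annihilated by all $L^\infty$ cocycles is the boundary of an $L^1$ chain
 of norm at most $\kappa'\|\zeta\|$.}
\end{equation}
After doubling $\kappa'$, the filling can be chosen to depend
continuously on $\zeta$, by the Bartle--Graves selection theorem
\cite[Proposition~7.2]{Michael}.

Let $J_m$ be the set of $i\in I_m$ with $\Hcb^3(H_i)\ne0$. For such $i$,
the coboundaries in degree three form a closed subspace, which is
therefore the annihilator of the $L^1$ cycles. So a nonzero class gives a
nonzero functional on these cycles. Normalize it to norm one, extend it
by Hahn--Banach, and apply $\sS$. We obtain a continuous cocycle
$\beta_i$ spanning $\Hcb^3(H_i)$, and an $L^1$ cycle $\zeta_i$, with
\begin{equation}\label{eq:dual}
 \|\beta_i\|\le1,\qquad\|\zeta_i\|\le2,\qquad\int\beta_i\,d\zeta_i=1 .
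\end{equation}
The cocycle identity at $*$ gives $\beta_i(*)=0$. The \emph{period} of a
three-chain $z=\sum q_a[\nu^a]$ over $\Theta$ is the function
\[
 \per z:\ t\longmapsto
 \Bigl(\sum_aq_a\int\beta_i\,d\nu^a_i(t)\Bigr)_{i\in J_{m(t)}}
 \in\RR^{J_{m(t)}}.
\]
It is Borel, and its coordinates are uniformly bounded.

\begin{proposition}[Cycles and their periods]\label{prop:periods}
Every cycle over $\Theta$ of degree one or two is a boundary. A
three-cycle is a boundary if and only if its period is zero. Every Borel
function $t\mapsto a(t)\in\RR^{J_{m(t)}}$ with uniformly bounded
coordinates is the period of a three-cycle.
\end{proposition}
\begin{proof}
The homotopy groups of $\cM(\Theta)$ are the homology groups of the
complex of vector spaces $\cM_n(\Theta)$, with the alternating sum of the
faces as differential. Let $\nu$ be a cycle in this complex, of degree
$n\in\{1,2,3\}$. If $n=3$, assume that all the integrals
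$\int\beta_i\,d\nu_i(t)$ vanish.

The transposes of $\sS$ and $\sH$ act on measures, and
$\nu=\sS\nu+\partial\sH\nu$. The measure $\sS\nu_i(t)$ is absolutely
continuous. As an element of the separable space $L^1(H_i^n)$ it is
weakly Borel in $t$, hence Borel. It is annihilated by all cocycles, by
\eqref{eq:admissible} and our assumption. So \eqref{eq:filling} gives a
uniformly bounded Borel family $b$ of measures with $\partial b=\nu$.
Subtract from each $b_i(t)$ its total mass times $\delta_*$. This does
not change its boundary, because $\nu_i(t)$ has mass zero. Thus $\nu$
bounds in $\cM(\Theta)$.

Conversely, all boundaries have zero integrals against the $\beta_i$.
Given $a$ as in the statement, put
$\nu_i(t)=a_i(t)\bigl(\zeta_i-\zeta_i(H_i^3)\delta_*\bigr)$ for
$i\in J_{m(t)}$, and $\nu_i(t)=0$ otherwise. By \eqref{eq:dual}, this is
a cycle in $\cM_3(\Theta)$ with integrals $a_i(t)$.

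Hence $\cM(\Theta)$ is two-connected, and integration against the
$\beta_i$ identifies its third homotopy group with the space of functions
$a$. By the Hurewicz theorem, its rational homology vanishes in degrees
one and two, and summation $\sum q_a[\nu^a]\mapsto\sum q_a\nu^a$ is an
isomorphism from $H_3$ onto $\pi_3$. Lemma~\ref{lem:positive} transfers
these conclusions to $\cP(\Theta)$.
\end{proof}

\subsection{Almost additive functions on a cube}
We need the following standard consequence of the Kalton--Roberts
theorem.

\begin{lemma}\label{lem:cube}
Let $J$ be finite and $R>0$. Let $\Omega$ be a bounded real function on
$[-R,R]^J$ such that $|\Omega(a+a')-\Omega(a)-\Omega(a')|\le\varepsilon$
whenever all three terms are defined. Then there is a linear form
$\lambda$ on $\RR^J$ with $|\Omega-\lambda|\le99\varepsilon$ on the cube.
\end{lemma}
\begin{proof}
Rescale so that $R=1$, and note that $|\Omega(0)|\le\varepsilon$. By
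Proposition~\ref{prop:inputs}(e), after subtracting a linear form we have
$|\Omega(1_A)|\le45\varepsilon$ for all $A\subset J$. Let $M$ be the
supremum of $|\Omega|$ on $[0,1]^J$. Every point of $[0,1]^J$ has the
form $\frac121_A+\frac12a'$ with $a'\in[0,1]^J$. Also,
$|\Omega(a/2)-\Omega(a)/2|\le\varepsilon/2$ for all $a$. Therefore
\[
 M\le2\varepsilon+\tfrac{45}2\varepsilon+\tfrac12M,
\]
so $M\le49\varepsilon$. For general $a$, the identity $a+a^-=a^+$ gives
$|\Omega(a)|\le2M+\varepsilon$.
\end{proof}

\subsection{The tautological cycle}
\begin{proof}[Completion of the proof of Theorem~\ref{thm:product}]
Put $\Theta_n=\bigsqcup_mG_m^n$. Let $\tau_n\in\cP_n(\Theta_n)$ be the
family $x\mapsto(\delta_{x_i}-\delta_*)_i$, where $x_i\in H_i^n$ is the
$i$th component of $x$. Then $\langle F,[\tau_n]\rangle=F$. Let $D$ be
the alternating sum of the pullbacks along the faces
$\Theta_n\to\Theta_{n-1}$. It carries chains over $\Theta_{n-1}$ to
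chains over $\Theta_n$, and
\[
 \begin{gathered}
 D\partial=\partial D,\qquad D^2=0,\qquad
 \partial[\tau_n]=D[\tau_{n-1}],\\
 \langle F,Db\rangle=d\langle F,b\rangle,\qquad \per Db=d\per b .
 \end{gathered}
\]
The chain $[\tau_1]$ is a cycle. By Proposition~\ref{prop:periods}, it
equals $\partial h_1$ for a chain $h_1$ over $\Theta_1$. Then
$[\tau_2]-Dh_1$ is a cycle, so it equals $\partial h_2$ for a three-chain
$h_2$ over $\Theta_2$. It follows that
\[
 z=[\tau_3]-Dh_2
\]
is a three-cycle over $\Theta_3$. Its period $\gamma$ has coordinates
\[
 \gamma_i(x)=\beta_i(x_i)-d(\per h_2)_i(x).
\]
Each coordinate is thus a bounded cocycle on the relevant group $G_m$.
Choose $R>0$ bounding all of them.

Let $\Xi=\bigsqcup_m[-R,R]^{J_m}$, so that $\gamma$ is a map
$\Theta_3\to\Xi$. By Proposition~\ref{prop:periods}, there is a
three-cycle $s$ over $\Xi$ whose period is the identity. Let $\Xi'$ be
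the space of pairs $(a,a')$ such that $a,a',a+a'$ lie in one of these
cubes. Let $p,p',p'':\Xi'\to\Xi$ be the maps with values $a,a',a+a'$. The
two cycles on the left below have period zero. Hence there are
four-chains $b_1$ over $\Xi'$ and $b_2$ over $\Theta_3$ with
\begin{equation}\label{eq:universal}
 (p'')^*s-p^*s-(p')^*s=\partial b_1,\qquad z-\gamma^*s=\partial b_2 .
\end{equation}

Now fix $m$ and a bounded three-cochain $F$ on $G_m$. The function
$\Omega=\langle F,s\rangle$ is bounded on $[-R,R]^{J_m}$, and
$v=\langle F,h_2\rangle$ is a bounded two-cochain on $G_m$. Pair
\eqref{eq:universal} with $F$ and use \eqref{eq:pairing}. This gives
\begin{align*}
 |\Omega(a+a')-\Omega(a)-\Omega(a')|&\le|b_1|\,\|dF\|,\\
 \|F-dv-\Omega\circ\gamma\|&\le|b_2|\,\|dF\| .
\end{align*}
Take $\lambda$ from Lemma~\ref{lem:cube}. The function
$\lambda\circ\gamma$ is a linear combination of the cocycles $\gamma_i$.
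So $f=F-dv-\lambda\circ\gamma$ satisfies
\[
 df=dF,\qquad \|f\|\le\bigl(99|b_1|+|b_2|\bigr)\|dF\| .
\]
The chains $b_1$ and $b_2$ were chosen before $m$ and $F$. Therefore
$\sup_m\kappa_4(G_m)<\infty$.
\end{proof}

\section{Arithmetic lattices and the vanishing theorem}
\label{sec:arithmetic}

We transfer the product estimate to lattices. The comparison with the
ambient group is Monod's ergodicity argument for products \cite{Mon10}.
We sort the places into five blocks, so that the constants do not depend
on the number of places.

\begin{proposition}[Uniform vanishing for arithmetic groups]
\label{prop:lattice}
Let $\bG$ be a product of simply connected simple Chevalley groups of
rank at most $r$. Let $E$ be a global field without real places, and let
$S$ be a finite set of at least five places containing all the
archimedean ones. Then $\Gamma=\bG(\mathcal O_{E,S})$ satisfies
$\Hb^4(\Gamma)=0$, and $\kappa_4(\Gamma)$ is bounded in terms of $r$
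alone.
\end{proposition}
\begin{proof}
Put $G=\prod_{v\in S}\bG(E_v)$. There are finitely many irreducible root
systems of rank at most $r$. So Theorems~\ref{thm:local} and
\ref{thm:product} give $\Hcb^4(G)=0$ and bound $\kappa_4(G)$ in terms of
$r$.

Partition $S$ into five nonempty sets, and write
$G=H_1\times\cdots\times H_5$ accordingly. The group $\Gamma$ is a
lattice in $G$. By strong approximation, it has dense image in each
$G/H_j$ \cite[Chapters~I and~II]{Margulis}. Let $Q_j<H_j$ be the product
of the standard Borel subgroups, and put $X_j=H_j/Q_j$.

The group $Q_j$ acts ergodically on $\Gamma\backslash G$. Indeed, by
Mautner's lemma, an invariant $L^2$ function is fixed by all root groups
of $H_j$, and hence by $H_j$. It is then a function on $G/H_j$ invariant
under a dense subgroup, so it is constant.

Consider the total complex
\[
 D^n=\bigoplus_{n_1+\cdots+n_5=n}
 L^\infty\bigl(X_1^{n_1+1}\times\cdots\times X_5^{n_5+1}\bigr)
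 \qquad(n_j\ge0)
\]
of the five deletion differentials. Integration of the first
$X_j$-variable against a quasi-invariant probability measure is a
contracting homotopy in the $j$th direction. It has norm one and
preserves continuous vectors. The usual formula for a tensor product of
contractions makes $D$ a strong resolution of $\RR$, with absolute bounds
in degrees at most five. Each space in the sum maps equivariantly onto
the amenable $G$-space $X_1\times\cdots\times X_5$. So the modules are
relatively injective for both $G$ and $\Gamma$
\cite[Theorem~5.7.1]{Mon01}. By Lemma~\ref{lem:resolution}, it suffices
to prove that
\begin{equation}\label{eq:same}
 (D^n)^\Gamma=(D^n)^G\qquad(n\le4),
\end{equation}
for then the two complexes have the same $H^4$ and the same $\kappa_4$.

If $n\le4$, each summand has $n_j=0$ for some $j$. It has the form
$L^\infty(X_j\times Z)$, where $H_j$ acts trivially on $Z$. Let $f$ be a
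$\Gamma$-invariant element, and let $o\in X_j$ be the base point. The
function $(g,z)\mapsto f(go,gz)$ descends to
$(\Gamma\backslash G)\times Z$, and it is invariant under right
translation of $g$ by $Q_j$. By ergodicity it is essentially independent
of $g$. Thus $f$ is $G$-invariant, which proves \eqref{eq:same}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In case (i), the radical of $G$ is amenable. The quotient by the radical
is a finite central quotient of a product of groups $\bG_i(\CC)$, with
each $\bG_i$ simply connected and simple of rank at most $r$.
Theorems~\ref{thm:local} and \ref{thm:product} apply to this product.
Lemma~\ref{lem:resolution} transfers the vanishing and the estimate to
continuous cochains on $G$.

In case (ii), suppose first that $\bG$ is semisimple and simply
connected. The field $K$ contains a global field without real places.
This is clear in positive characteristic. In characteristic zero it holds
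because an inverse limit of nonempty finite sets of real embeddings is
nonempty. Consequently every finite subset of $G=\bG(K)$ lies in a group
$\Gamma$ as in Proposition~\ref{prop:lattice}.

Let $c$ be a bounded four-cocycle on $G$, and let $C$ exceed the bound in
that proposition. Any finitely many of the equations $df(x)=c(x)$, for
$x\in G^4$, have a common solution in the compact space
\[
 \bigl[-C\|c\|,\,C\|c\|\bigr]^{G^3}.
\]
Hence all of them do.

For general $\bG$, let $\widetilde\bG$ be the simply connected cover of
its derived group. The map $\widetilde\bG(K)\to G$ has finite kernel, and
its image $G^+$ is normal with abelian quotient. Regard $c$ as a
homogeneous cocycle in $\ell^\infty(G^5)$. The complex
$\ell^\infty(G^{\bullet+1})$ is a strong relatively injective resolution
for $G^+$. By the case just proved and Lemma~\ref{lem:resolution}, $c$
has a $G^+$-invariant primitive of norm at most $C_r\|c\|$. Averaging
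over $G/G^+$ with an invariant mean makes this primitive $G$-invariant
and does not increase its norm.
\end{proof}

\begin{corollary}[The exact range of fields]\label{cor:sharp}
Let $r\ge2$, and let $K$ be an algebraic extension of a global field.
Then $\Hb^4(\Sp(2r,K);\RR)=0$ if and only if $K$ has no embedding in
$\RR$.
\end{corollary}
\begin{proof}
One direction is Theorem~\ref{thm:main}. Suppose that $K\subset\RR$. The
K\"ahler class of $\Sp(2r,\RR)$ is bounded. Its square is nonzero in
continuous cohomology, since the compact dual is a K\"ahler manifold of
complex dimension at least three. Thus $\Hcb^4(\Sp(2r,\RR))\ne0$.
Restriction to the lattice $\Sp(2r,\ZZ)$ is injective in bounded
cohomology \cite[Section~8.6]{Mon01}, and it factors through $\Sp(2r,K)$.
\end{proof}

\begin{corollary}[Stability of the five-term equation]\label{cor:five}
There is an absolute constant $C$ with the following property. If an
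$\SL(2,\Qbar)$-invariant function $f:\PP^1(\Qbar)^4\to\RR$ satisfies
$|df|\le\varepsilon$ everywhere, then $f$ is uniformly within
$C\varepsilon$ of an invariant function $f'$ with $df'=0$.
\end{corollary}
\begin{proof}
Point stabilizers are solvable, so Lemma~\ref{lem:resolution} applies to
the resolution $\ell^\infty(\PP^1(\Qbar)^{\bullet+1})$. By
Theorem~\ref{thm:main}, the bounded cocycle $df$ has an invariant
primitive $b$ with $\|b\|\le C\varepsilon$. Take $f'=f-b$.
\end{proof}

\end{document}
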